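\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{definition}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Conclusion}[Theorem]{Conclusion}
\newtheorem{Claim}[Theorem]{Claim}
\newtheorem{Subclaim}[Theorem]{Subclaim}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Convention}[Theorem]{Convention}
\newtheorem{Observation}[Theorem]{Observation}
\newtheorem{Remark}[Theorem]{Remark}
\newenvironment{Pf}[1]{\par\noindent{\bf Proof of the #1.}}{\par\bigskip}

\newcommand{\eop}[1]{$\bigstar_{\ref{#1}}$}
\newcommand{\li}{\ell_\infty}
\newcommand{\lc}{\ell_\infty/c_0}
\newcommand{\JJ}{\mathcal J}
\newcommand{\UU}{\mathcal U}
\newcommand{\cc}{\mathfrak c}
\newcommand{\rest}{\upharpoonright}
\newcommand{\supp}{\mathrm{supp}}

\begin{document}

\title{On the non-universality of $\ell_\infty/c_0$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

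\begin{abstract}
Assume the Open Colouring Axiom, which is a consequence of the Proper Forcing Axiom. We prove that the Banach space $\lc$ contains no isomorphic copy of its own $\li$-sum. Hence it is not isomorphically universal for Banach spaces of density continuum, and it is not isomorphic to any space of the form $\li(X)$.

Under the same assumption we further show that $\lc$ contains neither $\li(\omega_1)$ nor any ultrapower of $c_0$ by a free ultrafilter on $\omega$.
\end{abstract}

\section{Introduction.}

We study the subspaces of $\lc$ in the presence of forcing axioms. By an embedding we mean a linear isomorphism onto a closed subspace, with no bound placed on its distortion. A Banach space is called universal if every Banach space of density $\le\cc=2^{\aleph_0}$ embeds into it. We write $\li(X)$ for the space of bounded sequences in $X$.

The picture under $CH$ is given by two classical theorems.
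\begin{enumerate}
\item By Parovi\v cenko's theorem \cite{Pv}, every Banach space of density $\le\aleph_1$ embeds isometrically into $\lc$. So $CH$ makes $\lc$ universal.
\item Under $CH$ the spaces $\lc$ and $\li(\lc)$ are isomorphic. Lech Drewnowski and James Roberts \cite{DR} used this to prove from $CH$ that $\lc$ is primary.
\end{enumerate}

Christina Brech and Piotr Koszmider showed that both conclusions fail in the Cohen model. There $\lc$ contains neither $C[0,\omega_2]$ \cite{BK1} nor $\li(c_0(\cc))$ \cite{BK2}. Stevo Todor\v cevi\'c \cite{To2}, and Miko\l aj Krupski and Witold Marciszewski \cite{KM}, derived non-universality from combinatorial assumptions on $\cc$ which contradict Martin's Axiom. In the other direction, $MA+\neg CH$ is consistent with $\lc$ being universal, by \cite{BFZ}.

This leaves two questions. Does the Proper Forcing Axiom $PFA$, or the Open Colouring Axiom $OCA$, imply that $\lc$ is not universal? Does it imply that $\li(\lc)$ does not embed into $\lc$? For the background see \cite[\S6]{Ko}, \cite{BK2} and \cite{KR}. As far as we know, both questions have remained open.

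The analogous questions about the Boolean algebra $\mathcal P(\omega)/{\rm fin}$ are well understood, thanks to lifting theorems for homomorphisms, see \cite{Ve}, \cite{DH} and \cite{Fa}. However, even automorphisms of $\lc$ need not lift to operators on $\li$ \cite{KR}. The closest earlier result known to us is due to Alan Dow \cite{Do}. The space $\li(\lc)$ is $C(\overline W)$ for a non-compact cozero set $W\subseteq\beta\omega\setminus\omega$, and Dow proved from $PFA$ that there is no bounded linear extension operator from $C(\overline W)$ to $C(\beta\omega\setminus\omega)=\lc$. This excludes embeddings of one particular form.

We answer both questions positively, from $OCA$ alone. Conclusion \ref{conclus} states that under $OCA$ none of the spaces
\[
\li(\lc),\qquad \prod\nolimits_{\UU}\li^m,\qquad \li(\omega_1)
\]
embeds into $\lc$. The middle space is the Banach space ultraproduct by an arbitrary free ultrafilter $\UU$ on $\omega$.

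Let us describe the method. Its outline has a loose parallel in the paper \cite{DS} of Mirna D\v zamonja and Saharon Shelah, although no theorem of that paper is used. There a model is handled through a partial order of approximations, and approximations lying on different branches of a tree are amalgamated into one object. The last section of \cite{DS} defeats a would-be universal normed space by a second idea. Conditions are first made to agree on a root. They are then amalgamated in two opposite ways, which the target space cannot tell apart although an embedding would have to. (See \cite{Dz} for later uses of this idea.)

We work with vectors rather than models. Our approximations, introduced in \S\ref{approx}, are partial choices of signs. In \S\ref{roots} we amalgamate them along a tree and deduce from $OCA$ that the coordinates of their images are controlled by finite roots. This plays a role similar to that of the genericity and the $\Delta$-system lemma of \cite{DS}. In \S\ref{main} we keep the root fixed and put signs together in opposite ways.

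Several ingredients are borrowed. Passing to a set on which the norm of an operator has stabilized is the non-distortion argument of Robert James \cite{Ja}, used for $\li$ by Jonathan Partington \cite{Pt}. It is this step that lets us work without a lifting theorem. Claim \ref{luzin} is Luzin's argument on inseparable families, and our colourings are variants of Todor\v cevi\'c's colouring for gaps \cite{To1}. Supports on the branches of a binary tree and alternating blocks come from Boban Veli\v ckovi\'c \cite{Ve}. The auxiliary real in Claim \ref{cover} is the device by which Justin Moore \cite{Mo} derived Farah's axiom $OCA_\infty$ from $OCA$. The blocks in Subclaim \ref{diagonal} are as in Michel Talagrand's \cite{Ta}. An order-theoretic relative of our result on ultraproducts is due to Hugh Woodin, see \cite{DW}.

\begin{Convention}
(1) $OCA$ is the following axiom from \cite{To1}, where it is shown to follow from $PFA$. Suppose that a graph on a separable metrizable space $X$ has an edge relation which is open in $X^2$. Then either there is an uncountable clique, or $X$ is the union of countably many sets containing no edges.

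\noindent(2) Scalars are real. The non-embedding results follow for complex scalars too, since the complex $\lc$ is isomorphic, as a real space, to the real one.

\noindent(3) For $y\in\li(S)$ we let $\supp(y)=\{x\in S:\,y(x)\ne0\}$. If $T$ is an operator on $\li(S)$ and $A\subseteq S$, then $\|T\|_A$ is the norm of the restriction of $T$ to the vectors supported in $A$.

\noindent(4) The set ${}^\omega2$ is ordered lexicographically. The length of a sequence $t$ is $\lg(t)$, and $t\lhd\xi$ means that $t$ is an initial segment of $\xi$. For distinct $\xi,\xi'\in{}^\omega2$, the length of their longest common initial segment is $\Delta(\xi,\xi')$.

\noindent(5) $A\subseteq^\ast B$ means that $A\setminus B$ is finite. ``Almost all'' means all but finitely many.
\end{Convention}

\section{Approximations to vectors.}\label{approx}

\begin{Convention}\label{setting}
In this section and the next, $S$ is a set, $\JJ$ is an ideal on $S$, and $T:\,\li(S)\to\lc$ is a linear operator such that
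\[
\|T\|<4\qquad\mbox{and}\qquad \supp(y)\in\JJ\implies Ty=0.
\]
For each $y\in\li(S)$ we fix a sequence $\hat y\in\li$ representing $Ty$. No regularity of the map $y\mapsto\hat y$ is assumed.
\end{Convention}

\begin{Definition}
\begin{description}
\item{(1)} An {\em approximation} is a function $y:\,S\to\{-1,0,1\}$.
\item{(2)} For approximations $y,z$ we write $y\le z$ iff
\[
\{x\in\supp(y):\,z(x)\ne y(x)\}\in\JJ.
\]
\item{(3)} Approximations $y,y'$ are {\em compatible on} $A\subseteq S$ iff they agree on $A\cap\supp(y)\cap\supp(y')$.
\item{(4)} For an approximation $y$ we let
\[
P(y)=\{k:\,\hat y(k)>2\},\qquad N(y)=\{k:\,\hat y(k)<-2\},
\]
\[
H(y)=\{k:\,\hat y(k)>3\}.
\]
We call $y$ {\em heavy} iff $H(y)$ is infinite.
\item{(5)} Approximations $y,y'$ {\em clash} iff $P(y)\cap N(y')$ or $N(y)\cap P(y')$ is non-empty.
\end{description}
\end{Definition}

\begin{Observation}\label{heavy}
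If $B\subseteq S$ and $\|T\|_B>3$, then some heavy approximation is supported in $B$.

[Why? Take $v$ supported in $B$ with $\|v\|\le1$ and $\|Tv\|>3$. By binary expansion, $v=\sum_{i\ge1}2^{-i}\varphi_i$ for some approximations $\varphi_i$ supported in $B$. So $\|T\varphi_i\|>3$ for some $i$, and one of $\varphi_i,-\varphi_i$ is heavy.]
\end{Observation}

Although $T$ need not respect any order, the large values of $\hat y$ leave a trace when $y$ is extended.

\begin{Claim}\label{persist}
Suppose that $y,z$ are approximations.

\noindent(1) If $y\le z$, then $P(y)\subseteq^\ast\{k:\,\hat z(k)>0\}$ and $N(y)\subseteq^\ast\{k:\,\hat z(k)<0\}$.

\noindent(2) If $y\le z$, then $H(y)\subseteq^\ast P(z)$.

\noindent(3) If $-y\le z$, then $H(y)\subseteq^\ast N(z)$.
\end{Claim}

\begin{Pf}{Claim}
If $y\le z$, then $|2y-z|\le1$ outside a set in $\JJ$. Hence $\|T(2y-z)\|<4$, and so
\[
|2\hat y(k)-\hat z(k)|<4\quad\mbox{for almost all }k.
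\]
For such $k$, the inequalities $\hat y(k)>2$, $\hat y(k)<-2$ and $\hat y(k)>3$ imply $\hat z(k)>0$, $\hat z(k)<0$ and $\hat z(k)>2$ respectively. This gives (1) and (2).

If $-y\le z$, we obtain in the same way that $|2\hat y(k)+\hat z(k)|<4$ for almost all $k$. For such $k$, if $\hat y(k)>3$ then $\hat z(k)<-2$. \eop{persist}
\end{Pf}

\begin{Claim}\label{luzin}
Suppose that $I$ is uncountable, and that $z$ and $y_i$ are approximations with $y_i\le z$ for all $i\in I$. Then there are $i\ne i'$ in $I$ such that $y_i$ and $y_{i'}$ do not clash.
\end{Claim}

\begin{Pf}{Claim}
Let $D=\{k:\,\hat z(k)>0\}$. By Claim \ref{persist}(1), the sets $P(y_i)\setminus D$ and $N(y_i)\cap D$ are finite. So we can find $i\ne i'$ with
\[
P(y_i)\setminus D=P(y_{i'})\setminus D\qquad\mbox{and}\qquad N(y_i)\cap D=N(y_{i'})\cap D.
\]
Suppose that $k\in P(y_i)\cap N(y_{i'})$. If $k\in D$ then $k\in P(y_i)\cap N(y_i)$, and if $k\notin D$ then $k\in P(y_{i'})\cap N(y_{i'})$. Both of these sets are empty, so there is no such $k$. By symmetry, $N(y_i)\cap P(y_{i'})$ is empty too. \eop{luzin}
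\end{Pf}

\section{Trees and roots.}\label{roots}

\begin{Definition}\label{system}
(1) A {\em tree system} for $(S,\JJ)$ consists of a function $\pi:\,S\to{}^{<\omega}2$ and sets $S_0\subseteq S_1\subseteq\cdots$ with union $S$, such that
\begin{description}
\item{(a)} for all $n,m<\omega$ the set $S_{n,m}=\{x\in S_n:\,\lg(\pi(x))<m\}$ is finite,
\item{(b)} if $X\subseteq S$ and $X\cap S_n$ is finite for every $n$, then $X\in\JJ$.
\end{description}
(2) An approximation $y$ {\em lives on} $\xi\in{}^\omega2$ iff $\pi(x)\lhd\xi$ for all $x\in\supp(y)$.
\end{Definition}

We fix a tree system for the rest of the section. The next Claim, which is a theorem of $ZFC$, amalgamates approximations living on different branches.

\begin{Claim}\label{amalgam}
Suppose that for $i\in I$ we are given $\xi_i,r_i\in{}^\omega2$ and an approximation $y_i$ living on $\xi_i$. Suppose also that for all $i\ne i'$
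\begin{description}
\item{(1)} $\xi_i\ne\xi_{i'}$, $r_i\ne r_{i'}$, and $\xi_i<\xi_{i'}\iff r_i<r_{i'}$,
\item{(2)} $y_i$ and $y_{i'}$ are compatible on $S_{\Delta(r_i,r_{i'})}$.
\end{description}
Then there is an approximation $z$ such that $y_i\le z$ for all but countably many $i\in I$.
\end{Claim}

\begin{Pf}{Claim}
For $u\in{}^{<\omega}2$ let $\Xi_u=\{\xi_i:\,u\lhd r_i\}$. Let $I'$ be the set of $i\in I$ such that $\xi_i$ is neither the infimum nor the supremum of any non-empty $\Xi_u$. Then $I\setminus I'$ is countable.

Suppose that $i\in I'$ and $n<\omega$, and let $u=r_i\rest n$. The open interval $(\inf\Xi_u,\sup\Xi_u)$ contains $\xi_i$. So for some $m(i,n)<\omega$ it contains every branch extending $\xi_i\rest m(i,n)$. Any $\xi_{i'}$ in this interval lies between two members of $\Xi_u$. By (1), $r_{i'}$ then lies between two extensions of $u$, and hence extends $u$. We have shown that
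\[
\xi_i\rest m(i,n)\lhd\xi_{i'}\implies r_{i'}\rest n=r_i\rest n.\tag{$\ast$}
\]

For $x\in S$ let $n(x)$ be the least $n$ with $x\in S_n$. For $i\in I'$ let
\[
X_i=\{x\in S:\,\lg(\pi(x))<m(i,n(x))\}.
\]
By Definition \ref{system}(1)(a), each $X_i\cap S_n$ is finite. Hence $X_i\in\JJ$.

Suppose that $i\ne i'$ are in $I'$ and that $x\in(\supp(y_i)\setminus X_i)\cap\supp(y_{i'})$. Then $\pi(x)$ is a common initial segment of $\xi_i$ and $\xi_{i'}$ of length at least $m(i,n(x))$. By $(\ast)$ we have $\Delta(r_i,r_{i'})\ge n(x)$, so (2) gives $y_i(x)=y_{i'}(x)$.

We may therefore let $z(x)=y_i(x)$ whenever $i\in I'$ and $x\in\supp(y_i)\setminus X_i$, and $z(x)=0$ if there is no such $i$. Then $y_i\le z$ for all $i\in I'$. \eop{amalgam}
\end{Pf}

\begin{Theorem}\label{root}
Assume $OCA$. Then there are a branch $\xi^\ast\in{}^\omega2$, a partition of $\omega$ into infinite sets $L_0,L_1$, and for $j<\omega$ a set $Y_j$ of approximations and a number $n_j$, such that, letting
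\[
B_e=\{x\in S:\,\pi(x)\lhd\xi^\ast\ \&\ \lg(\pi(x))\in L_e\}\qquad(e<2),
\]
we have
\begin{description}
\item{(a)} every approximation living on $\xi^\ast$ belongs to some $Y_j$,
\item{(b)} for all $e<2$ and $j,k<\omega$ there is a finite set $F^e_{j,k}\subseteq S_{n_j}$, called a {\em root}, with the following property: if $y,y'\in Y_j$ are supported in $B_e$ and agree on $F^e_{j,k}$, then $k\notin P(y)\cap N(y')$.
\end{description}
\end{Theorem}

\begin{Pf}{Theorem}
Let $V$ be the set of pairs $(\xi,y)$ such that $y$ is an approximation living on $\xi$. We say that $(\xi,y),(\xi',y')\in V$ are {\em $n$-joined} iff $\xi\ne\xi'$, and $y,y'$ clash and are compatible on $S_n$.

\begin{Claim}\label{cover}
There are sets $V_j$ and numbers $n_j$, for $j<\omega$, such that $V=\bigcup_{j<\omega}V_j$ and no two members of $V_j$ are $n_j$-joined.
\end{Claim}

\begin{Pf}{Claim}
Let $W=V\times{}^\omega2$. We identify $(\xi,y,r)\in W$ with the point
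\[
(\xi,y,r,P(y),N(y))\in{}^\omega2\times{}^S\{-1,0,1\}\times{}^\omega2\times\mathcal P(\omega)\times\mathcal P(\omega).
\]
The set $S$ is countable, so the product topology makes $W$ separable and metrizable. Put an edge between $(\xi,y,r)$ and $(\xi',y',r')$ iff
\begin{description}
\item{(i)} $r\ne r'$, and $(\xi,y),(\xi',y')$ are $\Delta(r,r')$-joined,
\item{(ii)} $\xi<\xi'\iff r<r'$.
\end{description}

This relation is symmetric and irreflexive. To see that it is open, consider an edge. Let $n=\Delta(r,r')$ and $d=\Delta(\xi,\xi')$, and let $k$ witness the clash. If two approximations live on branches which split at $d$, then every point of $S_n$ in both supports lies in the finite set $S_{n,d+1}$. So we still have an edge after any change of the two vertices which preserves the following finite data: the first $d+1$ digits of $\xi,\xi'$, the first $n+1$ digits of $r,r'$, the restrictions of $y,y'$ to $S_{n,d+1}$, and the membership of $k$ in their sets $P$ and $N$.

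A clique satisfies the assumptions of Claim \ref{amalgam}, and its approximations clash pairwise. By Claim \ref{luzin}, every clique is therefore countable. So $OCA$ gives $W=\bigcup_{l<\omega}W_l$, where no $W_l$ contains an edge.

For $l<\omega$ and $u\in{}^{<\omega}2$, let $V_{l,u}$ be the set of $v\in V$ such that every finite extension of $u$ is an initial segment of some $r$ with $(v,r)\in W_l$. By the Baire category theorem, these countably many sets cover $V$.

Suppose that $v=(\xi,y)$ and $v'=(\xi',y')$ in $V_{l,u}$ are $\lg(u)$-joined, say with $\xi<\xi'$. Choose $r$ extending $u^\frown\langle0\rangle$ and $r'$ extending $u^\frown\langle1\rangle$ such that $(v,r),(v',r')\in W_l$. These two vertices form an edge, a contradiction. So we can let the $V_j$ list the sets $V_{l,u}$, with $n_j=\lg(u)$. \eop{cover}
\end{Pf}

Call $(j,k,m,\sigma)$ a {\em request} iff $j,k,m<\omega$ and $\sigma:\,S_{n_j,m}\to\{-1,0,1\}$. A pair $(\xi,w)$ {\em meets} this request iff
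\[
(\xi,w)\in V_j,\qquad \sigma\subseteq w\qquad\mbox{and}\qquad k\in N(w).
\]
For each request which can be met, we choose one pair meeting it and call it the {\em witness} of the request. There are only countably many requests. So there is $\xi^\ast\in{}^\omega2$ which is not the first coordinate of any witness.

We define $0=m_0<m_1<\cdots$ by induction. Given $m_i$, there are finitely many requests $(j,k,m_i,\sigma)$ with $j,k\le i$. Choose $m_{i+1}>m_i$ so that $\Delta(\xi^\ast,\xi)<m_{i+1}$ whenever $(\xi,w)$ is the witness of one of them. Let
\[
L_e=\bigcup\{[m_i,m_{i+1}):\,i\equiv e\ ({\rm mod}\ 2)\},\qquad Y_j=\{y:\,(\xi^\ast,y)\in V_j\}.
\]
Then (a) holds.

For (b), given $e,j,k$, choose $i\ge j,k$ with $i\not\equiv e\ ({\rm mod}\ 2)$, and let $F=F^e_{j,k}=S_{n_j,m_i}$. Suppose that $y,y'\in Y_j$ are supported in $B_e$ and agree on $F$, and yet $k\in P(y)\cap N(y')$. The request $(j,k,m_i,y'\rest F)$ is met by $(\xi^\ast,y')$, so it has a witness $(\xi,w)$. We have $\xi\ne\xi^\ast$. Also $k\in P(y)\cap N(w)$, so $y$ and $w$ clash.

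Let $x\in S_{n_j}\cap\supp(y)\cap\supp(w)$. Then $\pi(x)$ is an initial segment of both $\xi^\ast$ and $\xi$, so $\lg(\pi(x))<m_{i+1}$. As $x\in B_e$, this length is not in $[m_i,m_{i+1})$. Hence $x\in F$, and $w(x)=y'(x)=y(x)$. So $y$ and $w$ are compatible on $S_{n_j}$.

Thus $(\xi^\ast,y)$ and $(\xi,w)$ are $n_j$-joined members of $V_j$, contradicting Claim \ref{cover}. \eop{root}
\end{Pf}

\section{Non-universality of $\lc$.}\label{main}

\begin{Definition}\label{cases}
In each of three cases we define a set $S^\ast$, an ideal $\JJ^\ast$ on $S^\ast$, and the {\em large} subsets of $S^\ast$. For $A\subseteq\omega\times\omega$, the $m$-th {\em column} of $A$ is $A^{[m]}=A\cap(\{m\}\times\omega)$.
\begin{description}
\item{(A)} $S^\ast=\omega\times\omega$, and $\JJ^\ast$ consists of the sets all of whose columns are finite. A set is large iff it has infinitely many non-empty columns and each of them is infinite.
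\item{(B)} A free ultrafilter $\UU$ on $\omega$ is given, and $S^\ast=\{(m,i):\,i<m<\omega\}$. For $A\subseteq S^\ast$ let $M_A=\{m:\,A^{[m]}\ne\emptyset\}$. We put $A\in\JJ^\ast$ iff $M_A\notin\UU$. The set $A$ is large iff $M_A\in\UU$ and $|A^{[m]}|\to\infty$ as $m\to\infty$ in $M_A$.
\item{(C)} $S^\ast=\omega_1$ and $\JJ^\ast=\{\emptyset\}$. A set is large iff it is uncountable.
\end{description}
\end{Definition}

\begin{Theorem}\label{small}
Assume $OCA$, and consider any of the cases of Definition \ref{cases}. Suppose that $T:\,\li(S^\ast)\to\lc$ is a bounded linear operator which vanishes on every vector with support in $\JJ^\ast$. Then
\[
\inf\{\|T\|_A:\,A\mbox{ is large}\}=0.
\]
\end{Theorem}

The results announced in the Introduction are collected in the following

\begin{Conclusion}\label{conclus}
Assume $OCA$. Then
\begin{description}
\item{(1)} $\li(\lc)$ does not embed into $\lc$.
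\item{(2)} $\lc$ is not universal for Banach spaces of density $\le\cc$.
\item{(3)} $\lc$ is not isomorphic to $\li(X)$ for any Banach space $X$.
\item{(4)} If $\UU$ is a free ultrafilter on $\omega$, then $\prod_\UU\li^m$ does not embed into $\lc$. Neither does the ultrapower by $\UU$ of any Banach space containing a copy of $c_0$.
\item{(5)} $\li(\omega_1)$ does not embed into $\lc$.
\end{description}
\end{Conclusion}

\begin{Remark}
Here is the plan. If the infimum is positive, we can pass to a set on which Convention \ref{setting} holds and every large subset supports a heavy approximation. Disjointly supported heavy approximations can be amalgamated with any choice of signs, and by Claim \ref{persist} the image of the amalgam remembers every sign. In each case we show that $OCA$ does not allow it to remember that much. The Conclusion is proved after the Theorem.
\end{Remark}

\begin{Pf}{Theorem}
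Suppose that the infimum $\Lambda$ is positive. Multiplying $T$ by a scalar, we may assume that $3<\Lambda<4$. Choose a large set $S$ with $\|T\|_S<4$. From now on we restrict $T$ to $\li(S)$ and let $\JJ=\JJ^\ast\cap\mathcal P(S)$, so Convention \ref{setting} holds. As $\Lambda>3$, Observation \ref{heavy} shows that
\[
\mbox{every large subset of $S$ supports a heavy approximation.}\tag{$\otimes$}
\]

\underline{Case A}. Let $S_n=S\cap(n\times\omega)$, and let $\pi$ map each non-empty column of $S$ bijectively onto ${}^{<\omega}2$. This is a tree system, and we apply Theorem \ref{root} to it.

The set $B_0$ is large, because $L_0$ is infinite. Divide its non-empty columns into infinitely many infinite groups. By $(\otimes)$, for each $l<\omega$ there is a heavy $\varphi_l$ supported in the union of the $l$-th group. For $s\in{}^\omega\{-1,1\}$ let
\[
y_s=\sum_{l<\omega}s(l)\varphi_l,
\]
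where the sum is taken pointwise. This is an approximation supported in $B_0$, so $y_s\in Y_{j(s)}$ for some $j(s)$.

Each $S_n$ meets the supports of only finitely many $\varphi_l$. Hence the pair $(j(s),\,y_s\rest S_{n_{j(s)}})$ takes only countably many values. Choose $s\ne s'$ for which it is the same, and let $j=j(s)$. Then $y_s$ and $y_{s'}$ agree on every root $F^0_{j,k}$. By Theorem \ref{root}(b), they do not clash.

On the other hand, after exchanging $s$ and $s'$ if necessary, there is $l$ with $s(l)=1$ and $s'(l)=-1$. Then $\varphi_l\le y_s$ and $-\varphi_l\le y_{s'}$. By Claim \ref{persist},
\[
H(\varphi_l)\subseteq^\ast P(y_s)\cap N(y_{s'}).
\]
As $H(\varphi_l)$ is infinite, this is a contradiction.

\medskip
\underline{Case B}. For $m\in M_S$ let $h(m)$ be the largest integer with $4^{h(m)}\le|S^{[m]}|$. As $S$ is large, $h$ is finite-to-one. Let $\pi$ map $S^{[m]}$ onto ${}^{h(m)}2$ so that each value is taken at least $2^{h(m)}$ times on $S^{[m]}$. Let $S_n=S$ for all $n$. Since finite sets belong to $\JJ$, this is a tree system, and we apply Theorem \ref{root} to it.

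Fix $e<2$ such that $\{m\in M_S:\,h(m)\in L_e\}\in\UU$. For $m$ in this set, the $m$-th column of $B_e$ has at least $2^{h(m)}$ points. The other columns of $B_e$ are empty. So $B_e$ is large.

Any large set splits into two large sets, by halving each column as evenly as possible. So $B_e$ has infinitely many disjoint large subsets. By $(\otimes)$ there are heavy $\varphi_l$, for $l<\omega$, with disjoint supports included in $B_e$.

Let $\Omega=\prod_{m<\omega}{}^m\{-1,1\}$, with the product topology. For $s=\langle s_m:\,m<\omega\rangle\in\Omega$ define
\[
y_s(m,i)=\sum_{l<m}s_m(l)\varphi_l(m,i)\qquad\mbox{and}\qquad c_l(s)=\lim_{m\to\UU}s_m(l).
\]
Then $y_s$ is an approximation supported in $B_e$, and $c_l(s)\varphi_l\le y_s$ for every $l$. By Claim \ref{persist},
\[
c_l(s)=1\implies H(\varphi_l)\subseteq^\ast P(y_s),\qquad c_l(s)=-1\implies H(\varphi_l)\subseteq^\ast N(y_s).
\]

For $j,k<\omega$ let $C_{j,k}$ be the set of $s\in\Omega$ for which there is $y\in Y_j$, supported in $B_e$, such that $k\in P(y)$ and $y$ agrees with $y_s$ on $F^e_{j,k}$. The root is finite, so $C_{j,k}$ is clopen. Hence
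\[
C_j=\{s\in\Omega:\,s\in C_{j,k}\mbox{ for almost all }k\in H(\varphi_j)\}
\]
is a Borel set.

Suppose that $y_s\in Y_j$. If $k\in P(y_s)$, then $s\in C_{j,k}$, as witnessed by $y_s$ itself. If $k\in N(y_s)$, then $s\notin C_{j,k}$, by Theorem \ref{root}(b). Since $H(\varphi_j)$ is infinite, we conclude that
\[
y_s\in Y_j\implies[\,s\in C_j\iff c_j(s)=1\,].\tag{$\oplus$}
\]

\begin{Subclaim}\label{diagonal}
There is $s\in\Omega$ such that for all $j<\omega$ we have $s\in C_j\iff c_j(s)=-1$.
\end{Subclaim}

\begin{Pf}{Subclaim}
Choose open sets $O_j\subseteq\Omega$ such that $C_j\bigtriangleup O_j$ is meagre. Choose dense open sets $D_0\supseteq D_1\supseteq\cdots$ whose intersection is disjoint from every $C_j\bigtriangleup O_j$. For a finite initial segment $v$ of a member of $\Omega$, let $[v]$ be the basic open set which it determines.

By induction on $i$, we choose consecutive non-empty finite intervals $J_i$ partitioning $\omega$, and $u_i\in\prod_{m\in J_i}{}^m\{-1,1\}$. We require that for every $v\in\prod_{m<\min J_i}{}^m\{-1,1\}$
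\begin{description}
\item{(i)} $[v\cup u_i]\subseteq D_i$,
\item{(ii)} for each $j\le i$, the set $[v\cup u_i]$ is either included in $O_j$ or disjoint from it.
\end{description}
At stage $i$ there are finitely many requirements. Each can be met by lengthening $u_i$, and it stays met under further lengthening. So the choice is possible.

Let $p<2$ be such that the union of the $J_i$ with $i\equiv p\ ({\rm mod}\ 2)$ belongs to $\UU$. We define $s\rest J_i$ by induction on $i$. If $i\not\equiv p$, let $s\rest J_i=u_i$. If $i\equiv p$, then for $m\in J_i$ and $j<m$ let
\[
s_m(j)=-1\iff[s\rest\min J_i]\subseteq O_j.
\]

By (i), $s$ belongs to infinitely many $D_i$, and hence to all of them. So $s\in C_j\iff s\in O_j$ for all $j$. Now fix $j$, and let $i>j$ satisfy $i\equiv p$. Applying (ii) to $i-1$, we see that $[s\rest\min J_i]\subseteq O_j$ iff $s\in O_j$. So for all $m\in J_i$ we have $s_m(j)=-1$ iff $s\in C_j$. The union of these $J_i$ is in $\UU$, and the Subclaim follows. \eop{diagonal}
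\end{Pf}

For $s$ as in the Subclaim, $(\oplus)$ shows that $y_s$ belongs to no $Y_j$. This contradicts Theorem \ref{root}(a).

\medskip
\underline{Case C}. Here the supports can be taken disjoint, so no tree is needed. Fix $\Xi\subseteq{}^\omega2$ of size $\aleph_1$. By $(\otimes)$ there are heavy approximations $\varphi_{\xi,l}$, for $\xi\in\Xi$ and $l<\omega$, with pairwise disjoint supports. Let $V=\Xi\times{}^\omega\{-1,1\}$, and for $(\xi,s)\in V$ let
\[
y_{\xi,s}=\sum_{l<\omega}s(l)\varphi_{\xi,l}.
\]
Topologize $V$ by identifying $(\xi,s)$ with $(\xi,s,P(y_{\xi,s}),N(y_{\xi,s}))$. Put an edge between $(\xi,s)$ and $(\xi',s')$ iff $\xi\ne\xi'$ and $y_{\xi,s},y_{\xi',s'}$ clash. This is an open graph on a separable metrizable space.

The approximations in a clique have disjoint supports, so their pointwise sum is a common upper bound. By Claim \ref{luzin}, every clique is countable. So $OCA$ gives $V=\bigcup_{j<\omega}V_j$, where no $V_j$ contains an edge. For $j,k<\omega$ let
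\[
\Xi_{j,k}=\{\xi:\,(\exists s)[(\xi,s)\in V_j\ \&\ k\in N(y_{\xi,s})]\}.
\]
Choose $\xi\in\Xi$ such that no $\Xi_{j,k}$ is equal to $\{\xi\}$.

There are $j$ and $s\ne s'$ with $(\xi,s),(\xi,s')\in V_j$. We may assume that $s(l)=1$ and $s'(l)=-1$ for some $l$. By Claim \ref{persist} there is $k\in P(y_{\xi,s})\cap N(y_{\xi,s'})$. So $\xi\in\Xi_{j,k}$. By the choice of $\xi$, there is $(\xi',s'')\in V_j$ with $\xi'\ne\xi$ and $k\in N(y_{\xi',s''})$. Then $(\xi,s)$ and $(\xi',s'')$ form an edge in $V_j$, a contradiction. \eop{small}
\end{Pf}

\begin{Pf}{Conclusion}
In Cases A, B and C, let $Z$ be $\li(\lc)$, $\prod_\UU\li^m$ and $\li(\omega_1)$ respectively, and let $q:\,\li(S^\ast)\to Z$ be the natural map. In Case A it takes each column modulo $c_0$, in Case B it is the quotient map defining the ultraproduct, and in Case C it is the identity.

In every case $q$ vanishes on the vectors with support in $\JJ^\ast$, and it sends the characteristic function of each large set to a vector of norm $1$. Suppose that $E:\,Z\to\lc$ is bounded and linear, and that for some $c>0$ we have $\|Ez\|\ge c\|z\|$ for all $z$. Then $\|E\circ q\|_A\ge c$ for every large $A$, contradicting Theorem \ref{small}. This proves (1), (5) and the first statement of (4).

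The second statement of (4) follows, because $\prod_\UU\li^m$ is a subspace of the ultrapower of $c_0$. Part (2) follows from (1), because $\li(\lc)$ has cardinality $\cc$. For (3), if $\lc$ were isomorphic to $\li(X)$, we would have
\[
\li(\lc)\cong\li(\li(X))\cong\li(X)\cong\lc,
\]
contradicting (1). \eop{conclus}
\end{Pf}

\begin{Remark}
(1) $OCA$ cannot be replaced by $MA+\neg CH$ in Theorem \ref{small}. In the model of \cite{BFZ}, Martin's Axiom holds and every Boolean algebra of size $\le\cc$ embeds into $\mathcal P(\omega)/{\rm fin}$. There all three of our spaces have density $\cc$, and so they embed isometrically into $\lc$.

\noindent(2) Under $PFA$ our spaces have density $\aleph_2$. By Parovi\v cenko's theorem, this is the least possible density of a space which does not embed into $\lc$.

\noindent(3) Conclusion \ref{conclus}(3) shows that the proof of primariness in \cite{DR} cannot be carried out under $OCA$. We do not decide whether $\lc$ is primary under $OCA$, nor whether it then contains the smaller space $\li(c_0(\cc))$ considered in \cite{BK2}.
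\end{Remark}

\end{document}
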